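\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\newtheorem{Cor}[Main]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{M_{g,n}}
\newcommand{\DM}{\overline{M}_{g,n}}
\newcommand{\Mbar}{\overline{M}_{g,n}(a)}
\newcommand{\Mhat}{\widehat{M}_{g,n}(a)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\aut}{Aut}

\begin{document}

\title[Compactifying moduli of cone surfaces]{Compactifying the moduli space of hyperbolic cone surfaces with arbitrary angles}
\author{Claude}
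\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyperbolic surfaces with cone angles less than $2\pi$ are compactified by Hassett's weighted stable curves. We construct the corresponding compactification for arbitrary angles, as asked for by Sauvaget and by Chen--Mullane, together with a refinement of it over which the Weil--Petersson form extends. The boundary values of the form are found by writing it as a curvature integral, as in Perutz's treatment of vortices.

We also determine exactly when a complex-analytic compactification can do the same job. In positive genus this happens if and only if no angle exceeds $2\pi$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Cone surfaces and their degenerations}
Fix $g\geq 0$, $n\geq 1$ and $a\in[0,\infty)^n$ with $\sum a_i<2g-2+n$. A smooth $n$-pointed curve of genus $g$ has a unique conformal metric of curvature $-1$ with angle $2\pi a_i$ at the $i$th point, angle zero meaning a cusp. The moduli space of these metrics is therefore $\M$. Their holonomy gives it a closed two-form $\omega_a$, the Weil--Petersson form, whose definition is recalled in Section \ref{sec:WP}.

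When all $a_i<1$, Anagnostou, Mullane and Norbury \cite{AN,AMN} showed that the degenerations of the metrics are described by Hassett's space of stable curves with weights $1-a_i$ \cite{Has}, and that $\omega_a$ extends over it. Sauvaget \cite[\S 1.2]{Sau} expects a generalisation of Hassett's space for every $a$, over which $\omega_a$ extends with singularities, and states its construction as an open problem. Chen and Mullane pose it again as \cite[Problem 2.4(2)]{CM}. \emph{We construct such a compactification, and show that in general it cannot be a complex variety.}

\subsubsection{Stable cone surfaces}
With large angles, a subsurface with several ends, or with positive genus, can collapse. This leads to the following notion.

\begin{Defn}\label{def:stable}
An {\bf $a$-stable cone surface} of genus $g$ consists of finitely many {\bf pieces} and {\bf junctions}. A piece $X_v$ is a closed, connected, oriented hyperbolic cone surface of genus $g_v$ with $n_v$ distinguished points. These are called its {\bf branches}, and they include all cone points and cusps. The angle at the branch $h$ is $2\pi b_h\geq 0$. A junction $j$ consists of an integer $g_j\geq 0$, a set of labels $I_j\subset\{1,\dots,n\}$ and a non-empty set $H_j$ of branches. Each label and each branch belongs to exactly one junction. Putting $\kappa_j=2g_j-2+|I_j|+|H_j|$, we require that
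\begin{equation}\label{junction}
\kappa_j\geq 0,\qquad \sum_{h\in H_j}b_h=\sum_{i\in I_j}a_i-\kappa_j,
\end{equation}
that $\sum_v(2g_v-2+n_v)+\sum_j\kappa_j=2g-2+n$, and that identifying the branches within each junction produces a connected space. The set of isomorphism classes is denoted by $\Mbar$.
\end{Defn}

A junction with $\kappa_j=0$ is either an ordinary marked point or a pair of cusps. In general (\ref{junction}) prescribes only the total angle at a junction, and its division among the branches is a real modulus.

\subsubsection{Twists}
Let $C$ be a stable $n$-pointed curve of genus $g$, with dual graph $\Gamma$ and edge set $E$. A vertex $v$ has genus $g_v$ and carries $n_v$ half-edges, legs included.

\begin{Defn}
A {\bf twist} is a real function $w$ on the half-edges, equal to $a_i$ on the $i$th leg, with $w(h)=-w(h')$ for each edge $e=\{h,h'\}$. We write $w_e^2=w(h)^2$, we write $w(v)$ for the vector of values at $v$, and we put
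\[ \delta_v=2g_v-2+n_v-\sum_{h\text{ at }v}w(h). \]
The twist is {\bf feasible} if $\delta_v\geq 0$ for all $v$. We then call $v$ {\bf hyperbolic} if $\delta_v>0$ and {\bf flat} if $\delta_v=0$. Direct each edge with $w_e^2\neq0$ away from its positive half-edge. A feasible twist is {\bf admissible} if there is no directed cycle and no edge is directed into a hyperbolic vertex. The set of isomorphism classes of pairs $(C,w)$, with $w$ admissible, is denoted by $\Mhat$.
\end{Defn}

Given such a pair, the component $C_v$ carries a metric with angles $2\pi w(v)$. It is hyperbolic or flat according to the type of $v$, and in the flat case it is defined up to scale (see Section \ref{sec:review}). There is a contraction map
\[ q\colon\Mhat\to\Mbar. \]
The pieces of $q(C,w)$ are the normalised hyperbolic components. Its junctions are the connected components of the union of the flat components, the nodes and the marked points, and $g_j$ is the arithmetic genus. Adding up the equations $\delta_v=0$ over a junction gives (\ref{junction}).

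Since $\Gamma$ is connected and $\sum\delta_v=2g-2+n-\sum a_i>0$, the feasible twists form a non-empty closed convex set. For $\lambda\in(0,\infty)^E$ we may therefore define
\begin{equation}\label{energy}
\mathcal{E}(\lambda)=\min\Big\{\sum_e\lambda_ew_e^2 : w\text{ feasible}\Big\}.
\end{equation}
The minimiser $w^\lambda$ is unique, and depends continuously on $\lambda$.

\subsection{Statement of results}
We use plumbing charts on the Deligne--Mumford space $\DM$. Near a curve with graph $\Gamma$, such a chart is a small polydisc $B$ with coordinates $(s,t)$. Here $s$ gives the moduli of the pointed components, each of which has disjoint coordinate discs $\{|z_h|<2\}$ about its special points, holomorphic in $s$. The node $e=\{h,h'\}$ is smoothed by $z_hz_{h'}=t_e$. We write $B^\circ$ for the locus where all $t_e\neq0$, and $\widehat{B}$ for the set of points of $B$ equipped with an admissible twist.

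\begin{Main}\label{thm:space}
The sets $\Mhat$ and $\Mbar$ are compact metrisable spaces, each containing $\M$ as a dense open subset, and the maps
\[ \DM\longleftarrow\Mhat\stackrel{q}{\longrightarrow}\Mbar \]
are continuous and surjective. They have the following properties.
\begin{enumerate}
\item[(a)] A sequence in $B^\circ$ converges to $(C,w)\in\widehat B$ if and only if the curves converge to $C$ and the metrics converge, smoothly away from the special points, to those defined by $w$. On flat components this is understood after rescaling; the unscaled metrics tend to zero there.
\item[(b)] If $s_k\to s$ and $R_k^{-1}\log|t_{k,e}|^{-1}\to\lambda_e\in(0,\infty)$ for all $e$, where $R_k\to\infty$, then $(s_k,t_k)$ converges to $((s,0),w^\lambda)$.
\item[(c)] If all $a_i<1$, then $\Mbar$ is Hassett's space with weights $1-a_i$.
\end{enumerate}
\end{Main}

For a hyperbolic vertex, $\omega_{w(v)}$ denotes the Weil--Petersson form on $M_{g_v,n_v}$. For a flat vertex it denotes the analogous curvature integral (\ref{flatform}), which is zero when $g_v=0$.

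\begin{Main}\label{thm:form}
On $B^\circ$ one has
\[ \omega_a=-\pi\ii\,d\Lambda,\qquad \Lambda=\sum_mQ_m\,ds_m-\sum_eP_e\,\frac{dt_e}{t_e}, \]
for smooth functions $Q_m$, $P_e$ which extend continuously to $\widehat B$. Moreover:
\begin{enumerate}
\item[(a)] $P_e=w_e^2$ wherever $t_e=0$.
\item[(b)] On the locus where $t=0$ and $w$ is fixed, the $Q_m$ are smooth and
\[ -\pi\ii\,d\Big(\sum_m Q_m\,ds_m\Big)=\sum_v\omega_{w(v)}. \]
\item[(c)] $\widehat B$ is homeomorphic to the closure of the graph of $\Lambda$ in the logarithmic cotangent bundle of $B$. This remains true for any other $(1,0)$-form with the same differential and with bounded coefficients $Q_m$, $P_e$.
\end{enumerate}
\end{Main}

Thus $\Mhat$ can be recovered from $\omega_a$ alone. It is the smallest compactification over $\DM$ on which the form has continuous logarithmic primitives.

\begin{Cor}
For $t_k$ as in Theorem \ref{thm:space}(b), the restrictions of $\omega_a$ to the slices $\{t=t_k\}$ converge as currents to $\sum_v\omega_{w^\lambda(v)}$.
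\end{Cor}
\begin{proof}
Theorem \ref{thm:space}(b) allows any convergent sequence $s_k$. Hence $Q_m(\cdot,t_k)$ converges locally uniformly to its value at $t=0$, $w=w^\lambda$. Now apply $d$ and use Theorem \ref{thm:form}(b).
\end{proof}

\begin{Rk}
What extends continuously is the primitive; we do not assert this of the coefficients of $\omega_a$ itself. The boundary form in (b) is the pullback by $q$ of the Weil--Petersson forms of the pieces whenever the flat components are rational. By (\ref{junction}), this is always so if $g=0$ or $\sum\max(a_i-1,0)<1$. Flat components of positive genus contribute terms which are visible only on $\Mhat$.
\end{Rk}

Hassett's spaces are projective, and one might hope for an algebraic substitute for ours. By a {\bf complex compactification} we mean a compact normal complex space $Z$ containing $\M$ as a dense Zariski open set, such that the identity is a bimeromorphic map to $\DM$. Say that $\omega_a$ is {\bf mild} on $Z$ if every point has a neighbourhood $U$, and a potential $G$ for $\omega_a$ on $U\cap\M$, with
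\[ G(\gamma(\tau))=o(\log|\tau|)\qquad(\tau\to0) \]
for every holomorphic disc $\gamma$ in $U$ which lies in $\M$ for $\tau\neq 0$. Bounded potentials qualify, as do those of $\log\log$ growth.

\begin{Main}\label{thm:complex}
The following are equivalent.
\begin{enumerate}
\item[(a)] The form $\omega_a$ is mild on some complex compactification.
\item[(b)] For some complex compactification $Z$, the identity of $\M$ extends to a continuous map $Z\to\Mbar$.
\item[(c)] The map $\Mhat\to\DM$ is a homeomorphism.
\item[(d)] Either all $a_i\leq1$, or $g=0$ and there are no two disjoint sets $I\subset\{1,\dots,n\}$ each satisfying $\sum_{i\in I}(1-a_i)>1$.
\end{enumerate}
\end{Main}

\subsection{Vortices and earlier work}
Our use of a curvature integral parallels that of Perutz \cite{Per}. He exhibits the K\"ahler form on the moduli space of abelian vortices, and its extension to families of surfaces, as a fibre integral. Up to normalisation the integrand is $c\wedge(\Omega_0-c/2)$, where $c$ is the curvature of a universal line bundle and $\Omega_0$ is a background two-form. When the $a_i$ are positive integers, the ratio of a cone metric to a smooth hyperbolic metric is the squared norm of a vortex field \cite{Wit,Bap}. This suggests taking $c=\Omega_0-\Omega$, where $\Omega$ is the curvature form of the family of cone metrics, and the integrand becomes $\frac12(\Omega_0^2-\Omega^2)$. That expression makes sense for all real angles, for any background, and for flat metrics. It also needs no positivity of $\omega_a$. From it we extract a primitive which only involves the metric away from the nodes.

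The curvature formula for $\omega_a$ is due to Wolpert \cite{Wol} for closed surfaces and to Schumacher--Trapani \cite{ST} for angles below $2\pi$. Our primitive is a relative of the accessory parameters studied in genus zero by Takhtajan--Zograf \cite{TZ}. Twists come from the theory of differentials \cite{FP}, and real twists close to ours index the terms of the recursion in \cite[\S 2]{Sau}. Limits with collapsed components and singular hyperbolic metrics on the others occur in work of Deroin--Tholozan on branched structures \cite{DT}. The obstruction behind Theorem \ref{thm:complex} is the function $\lambda_1\lambda_2/(\lambda_1+\lambda_2)$. It is familiar from the invariant metric on the Jacobi line bundle \cite{BKK} and from the description of height jumping by electrical networks \cite{BHJ}; the minimisation (\ref{energy}) is a one-sided version of the network problem.

\section{Cone metrics and curvature integrals}
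\subsection{Review of cone metrics}\label{sec:review}
Let $X$ be a compact Riemann surface of genus $g$ with $n$ marked points, and $X^\circ$ their complement. For $w\in\R^n$ put $\delta=2g-2+n-\sum w_i$. Call $w$ hyperbolic if $\delta>0$ and all $w_i\geq0$, and flat if $\delta=0$. A {\bf metric of type $w$} is a conformal metric $\rho=e^\varphi|dz|^2$ on $X^\circ$, of curvature $-1$ or $0$ accordingly, with
\[ \varphi=(w_i-1)\log|z|^2+O(1) \]
at the $i$th point. In the hyperbolic case with $w_i=0$ we ask instead for a cusp. Flat metrics of type $w$ are found by solving a linear equation, and are unique up to scale. For hyperbolic metrics we quote the following.

\begin{Prop}\label{prop:classical}
\begin{enumerate}
\item[(a)] \cite{Hei,McO,Tro} For hyperbolic $w$ there is a unique metric of type $w$. Its area is $2\pi\delta$.
\item[(b)] \cite{Nit,Hei,FSX} A conformal metric of curvature $-1$ on a punctured disc is given near the puncture, in a suitable holomorphic coordinate $\hat z$, by
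\[ \frac{4w^2|\hat z|^{2w-2}}{(1-|\hat z|^{2w})^2}|d\hat z|^2\quad(w>0)\qquad\text{or}\qquad\frac{|d\hat z|^2}{|\hat z|^2\log^2|\hat z|}\quad(w=0). \]
\end{enumerate}
\end{Prop}

Call a function near a puncture {\bf tame} if it is bounded and has finite Dirichlet integral. Products of tame functions are tame. From (b), or directly in the flat case, one sees that
\begin{equation}\label{asymp}
z\varphi_z\text{ is tame},\qquad z\varphi_z\to w_i-1,\qquad |z|^2\varphi_{z\bar z}\to0 .
\end{equation}
We shall use logarithmic cutoffs $\chi_\epsilon(z)$, which vanish near the puncture, increase to $1$, and satisfy $\|d\chi_\epsilon\|_{L^2}\to0$. Integration by parts against $\chi_\epsilon^2f$ shows that a bounded function $f$ with integrable Laplacian is tame.

\subsubsection{Dependence on parameters}
Let $\pi\colon\X\to S$ be a holomorphic family of smooth pointed curves over a polydisc, with disjoint coordinate discs $\{|z_i|<2\}$ about the marked points. Let $\X^\circ$ be the complement of the marked sections. Fix $w$, and a point $s_0\in S$.

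\begin{Lem}\label{lem:smooth}
Near $s_0$, the metrics of type $w$ (suitably scaled, if flat) form a smooth metric on the vertical tangent bundle of $\X^\circ$. In each coordinate disc, $\varphi(s,z)-\varphi(s_0,z)$ and all its $s$-derivatives are tame, locally uniformly in $s$.
\end{Lem}
\begin{proof}
Trivialise the family smoothly, preserving $z_i$ on $\{|z_i|\leq3/2\}$. Choose a smooth family of conformal metrics $k_s$ which equal $\rho_{s_0}$ on these discs, and everywhere when $s=s_0$. Let $\Delta_s$ and $K_s$ be their Laplacians and curvatures, and write $\rho_s=e^uk_s$. In the flat case $\Delta_su=2K_s$. By conformal invariance this is a linear equation with smooth data on the closed surface, and the claim follows.

In the hyperbolic case the equation is $\Delta_su=2(e^u+K_s)$. Let $\mathcal B$ be the Banach algebra of bounded continuous functions on $X^\circ$ which are of class $C^{0,1/2}$ outside the discs $\{|z_i|<1/2\}$. For $f\in\mathcal B$, exhaustion and the maximum principle give a solution $Lf$ of $(\Delta_{s_0}-2)Lf=f$ with $\sup|Lf|\leq\frac12\sup|f|$. It is the only bounded solution, because bounded subharmonic functions on $X^\circ$ are constant. By interior estimates, $L$ is bounded from $\mathcal B$ to $\mathcal B$, and to $C^{2,1/2}$ of the complement of the unit discs. That complement contains the support of $\Delta_s-\Delta_{s_0}$. Hence
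\[ (s,f)\mapsto\Delta_sLf-2(e^{Lf}+K_s) \]
is a smooth map to $\mathcal B$. It vanishes at $(s_0,0)$, where its $f$-derivative is the identity. The implicit function theorem gives a solution $u=Lf_s$ with $f_s$ smooth in $s$, and elliptic regularity makes $u$ smooth on $\X^\circ$. On the discs, each $s$-derivative of $u$ is bounded and has bounded $\Delta_{s_0}$. Since the area is finite, it is tame.
\end{proof}

Put $dd^c=\frac{\ii}{2\pi}\partial\bar\partial$. The curvature form
\[ \Omega=dd^c\varphi \]
is a closed $(1,1)$-form on the total space $\X^\circ$. On a fibre it is $1/2\pi$ times the area form if $w$ is hyperbolic, and zero if $w$ is flat. By Lemma \ref{lem:smooth} the fibre integral $\pi_*(\Omega^2)$ converges absolutely and is continuous in $s$. For flat $w$ it does not depend on the scaling, and we define
\begin{equation}\label{flatform}
\omega_w=2\pi^2\,\pi_*(\Omega^2).
\end{equation}
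In genus zero the flat metric is $\prod|z-p_i|^{2w_i-2}|dz|^2$, so $\Omega=0$ and $\omega_w=0$.

Let $\xi=\partial_s+\xi^z\partial_z$ be a smooth lift of type $(1,0)$ of a tangent vector to $S$. Its divergence is $\dv\xi=\xi\varphi+\partial_z\xi^z$. If $\xi^z=O(|z|)$ at the punctures, then
\begin{equation}\label{area}
\int_{X_s}(\dv\xi)\,\Omega=0 .
\end{equation}
This is trivial in the flat case. In the hyperbolic case, if $\xi^z$ vanishes near the punctures, the integral is the derivative of the constant $\delta$. Adding a vertical field which is $O(|z|)$ contributes boundary terms of size $O(|z|^2e^\varphi)$, and these tend to zero.

\subsection{The Weil--Petersson form as a curvature integral}\label{sec:WP}
Take $w=a$. The coordinate $\hat z$ of Proposition \ref{prop:classical}(b) can be chosen to depend smoothly on $s$. Indeed, a developing map $f_s$ on the universal cover of an annulus about the puncture is smooth in $s$. So is its limit at the puncture, which is the fixed point of the holonomy or, if $a_i$ is a positive integer, the mean of $f_s$ over a circle. After normalising $f_s$ by an isometry we have $\hat z=f_s^{1/a_i}$ or $\hat z=e^{2\pi\ii f_s}$. Cauchy's formula then gives smoothness on the whole disc.

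Locally on $S$, choose a smooth trivialisation of $\X$ which preserves $\hat z$ near each puncture. The hyperbolic structures define flat $\mathrm{PSU}(1,1)$-connections $A_s$, which we may now take to be independent of $s$ near the punctures. The {\bf Weil--Petersson form} is
\begin{equation}\label{goldman}
\omega_a(\partial_1,\partial_2)=2\int_{X^\circ}\tr(\partial_1A\wedge\partial_2A).
\end{equation}
This is the pullback, by the holonomy map, of Goldman's form with fixed boundary conjugacy classes \cite{Gol,GHJW}; see \cite{Mon} for cone surfaces.

\begin{Prop}\label{prop:WP}
$\omega_a=2\pi^2\,\pi_*(\Omega^2)$.
\end{Prop}
\begin{proof}
Let $\psi$ be the projection onto the vertical tangent bundle defined by the trivialisation, and let $D$ be the Chern connection of that bundle. In a local unitary frame, $\psi$ is a complex one-form and $D=d-\ii\alpha$, with $d\alpha=-2\pi\Omega$. Put $\sigma=\frac{\ii}{2}\psi\wedge\bar\psi$. Consider the connection on $\X^\circ$, and its curvature, given by
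\[ \mathbb A=\frac12\begin{pmatrix}-\ii\alpha&\psi\\ \bar\psi&\ii\alpha\end{pmatrix},\qquad
F=\frac12\begin{pmatrix}-\ii(d\alpha+\sigma)&D\psi\\ D\bar\psi&\ii(d\alpha+\sigma)\end{pmatrix}. \]
It restricts to $A_s$ on each fibre. Since $\sigma^2=0$ and $d(\psi\wedge D\bar\psi)=D\psi\wedge D\bar\psi-2\,d\alpha\wedge\sigma$,
\begin{equation}\label{transgress}
-\tr F^2=2\pi^2\Omega^2-\tfrac12\,d(\psi\wedge D\bar\psi).
\end{equation}
Let $Y$ be the horizontal lift of a real tangent vector, and $\xi$ its $(1,0)$-part. In the holomorphic frame $\partial_z$ we have $D=d+\partial\varphi$, which gives, on a fibre,
\begin{equation}\label{torsion}
\iota_YD\psi=\big((\dv\xi)\,dz+\partial_{\bar z}\xi^z\,d\bar z\big)\otimes\partial_z .
\end{equation}

Choose a second unitary connection $D'=D-\ii\beta$, where $\beta$ vanishes on vertical vectors, which near the punctures is pulled back from the model disc by $\hat z$. There $D'\psi=0$, so $\ii\beta(Y)=\dv\xi$. Also $\xi^z$ is holomorphic in $z$ and vanishes at $0$. By Lemma \ref{lem:smooth} and (\ref{asymp}), $\beta(Y)$ is tame.

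The connection built from $D'$ is $\mathbb A'=\mathbb A-\beta J$, with $J=\frac12\operatorname{diag}(\ii,-\ii)$. Its curvature $F'$ vanishes near the punctures. On a fibre, $\iota_YF'$ differs from the derivative of $A_s$ by $d_A$ of a compactly supported section. Therefore (\ref{goldman}) reads $\omega_a=-\pi_*\tr F'^2$.

We claim that $F'$ may be replaced by $F$ here. On a fibre, $\iota_YF=\iota_YF'-d_A(\beta(Y)J)$. The cross terms integrate to zero, since $\iota_YF'$ is $d_A$-closed with compact support. The remaining term is
\[ \tr\big(d_A(f_1J)\wedge d_A(f_2J)\big)=-\tfrac12\,d(f_1\,df_2), \]
where $f_1$ and $f_2$ are tame. Inserting $\chi_\epsilon$ shows that its integral is zero too.

It remains to dispose of the last term of (\ref{transgress}). Near a puncture $\psi\wedge D\bar\psi$ is a multiple of $\beta\wedge\sigma$, which restricts to zero on the hypersurfaces $|\hat z|=\epsilon$. So Stokes' theorem has no boundary term, and the fibre integral in question is a multiple of $d\,\pi_*(\psi\wedge D\bar\psi)$. Finally, $\pi_*(\psi\wedge D\bar\psi)=0$ by (\ref{torsion}) and (\ref{area}).
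\end{proof}

\subsection{A primitive for the curvature integral}
Now let $w$ be hyperbolic or flat. Let $\rho_0$ be any smooth conformal metric on the fibres of $\X^\circ$ which is independent of $s$ on the punctured discs $\{0<|z_i|\leq1\}$. Denote its curvature form by $\Omega_0$ and its divergence by $\dv_0$. Write $\rho=e^u\rho_0$, so that $\Omega=\Omega_0+dd^cu$.

\begin{Prop}\label{prop:primitive}
For lifts $\xi$ with $\xi^z=0$ on those discs, the formula
\begin{equation}\label{primitive}
\Theta(\xi)=\int_{X_s}\Big(\frac{\ii}{2\pi}\,u_z^2\,\partial_{\bar z}\xi^z\,dz\wedge d\bar z-2\,\partial u\wedge\iota_\xi\Omega_0-2(\dv_0\xi)\,\Omega\Big)
\end{equation}
defines a smooth $(1,0)$-form $\Theta$ on $S$, and
\[ \omega_w=2\pi^2\,\pi_*(\Omega_0^2)-\pi\ii\,d\Theta . \]
\end{Prop}
\begin{proof}
Both $\Omega_0^2$ and the integrand of (\ref{primitive}) vanish on the discs. We may therefore alter $\rho_0$ inside the discs, independently of $s$, without affecting the statement. Working near $s_0$, arrange that $\rho_0=\rho_{s_0}$ close to the punctures. Then $u$ and its $s$-derivatives are tame. We have
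\[ \Omega^2-\Omega_0^2=-\frac{\ii}{2\pi}\,d\big(\partial u\wedge(\Omega_0+\Omega)\big). \]
Multiply by $\chi_\epsilon$ and integrate over the fibres. Each error term is the integral of a bounded function times $d\chi_\epsilon$ times a square-integrable one-form, so it tends to zero. By Proposition \ref{prop:WP} or (\ref{flatform}), the asserted identity holds, in the sense of currents, for the $(1,0)$-form $\Theta=\pi_*(\partial u\wedge(\Omega_0+\Omega))$.

We must show that this form is given by (\ref{primitive}). On a fibre,
\[ \iota_\xi\,dd^cu=\frac{\ii}{2\pi}\big(\bar\partial(\xi u)-u_z\,\partial_{\bar z}\xi^z\,d\bar z\big). \]
Hence $\Theta(\xi)$ is the sum of the first two terms of (\ref{primitive}) and
\[ \int(\xi u)(\Omega_0+\Omega)-\frac{\ii}{2\pi}\int\partial u\wedge\bar\partial(\xi u)
=\int(\xi u)(\Omega_0+\Omega+dd^cu)=2\int(\xi u)\,\Omega. \]
Tameness again justifies the integration by parts. Since $\xi u=\dv\xi-\dv_0\xi$, equation (\ref{area}) turns this into the third term. Smoothness is clear from (\ref{primitive}).
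\end{proof}

The integrand of (\ref{primitive}) involves only the fibrewise differential $du$ and its derivatives. It does not see the scale of the metric, and so it survives when a component collapses.

\section{Degenerating families of cone surfaces}
\subsection{Admissible twists as minimisers}

\begin{Lem}\label{lem:twists}
\begin{enumerate}
\item[(a)] Let $w$ be feasible and $\lambda\in(0,\infty)^E$. Suppose there are numbers $y_v\leq0$, vanishing at the hyperbolic vertices, such that $y_v-y_{v'}=\lambda_ew(h)$ whenever $e=\{h,h'\}$ with $h$ at $v$ and $h'$ at $v'$. Then $w=w^\lambda$.
\item[(b)] An admissible twist is determined by the numbers $w_e^2$.
\item[(c)] Every admissible twist is a limit of twists $w^\lambda$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) For any feasible $w'$, with associated numbers $\delta'_v$,
\[ \sum_e\lambda_ew(h)\big(w'(h)-w(h)\big)=\sum_vy_v(\delta_v-\delta'_v)=-\sum_vy_v\delta'_v\geq0 . \]
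Consequently
\begin{equation}\label{convex}
\sum_e\lambda_ew_e'^2\geq\sum_e\lambda_ew_e^2+\sum_e\lambda_e(w'-w)_e^2 .
\end{equation}

(b) Let $w$ be admissible and $E^+$ its set of directed edges. Let $-y_v$ be the greatest length of a directed path ending at $v$. Then $y$ vanishes at the hyperbolic vertices and strictly decreases along directed edges. So the relation in (a) defines numbers $\lambda_e>0$ for $e\in E^+$. The same calculation gives (\ref{convex}), summed over $E^+$, for every feasible $w'$ vanishing on the other edges. If $w'$ has the same squares as $w$, it follows that $w'=w$.

(c) Extend $\lambda$ by $\lambda_e=R$ for $e\notin E^+$. Then $\mathcal E(\lambda)\leq\sum_{E^+}\lambda_ew_e^2$. Thus $w^\lambda$ stays bounded as $R\to\infty$. Any limit point is feasible, vanishes off $E^+$, and has energy on $E^+$ at most that of $w$. By (\ref{convex}) it equals $w$.
\end{proof}

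\subsection{Limits of cone metrics}
Let $\X\to B$ be the family over a plumbing chart, and let $X_b^\circ$ be the fibre over $b$ without its nodes and marked points. On the punctured components choose conformal metrics $\rho_0$, smooth in $s$, which equal $|dz_h/z_h|^2$ on $\{0<|z_h|\leq1\}$. They are compatible with plumbing, so they define metrics on all the $X_b^\circ$. After shrinking $B$, these have uniformly bounded geometry, and their curvatures $K_0$ satisfy $\int|K_0|\,dA_0\leq C$. For $b\in B^\circ$ write the cone metric as $e^u\rho_0$. Then
\begin{equation}\label{liouville}
\Delta_0u=2(e^u+K_0).
\end{equation}

\begin{Lem}\label{lem:bounds}
There are constants, independent of $b\in B^\circ$, such that $u\leq C_0$ and $|\nabla^ju|_{\rho_0}\leq C_j$ on $X_b^\circ$ for each $j\geq1$.
\end{Lem}
\begin{proof}
Every point is the centre of a conformal disc $U$ of a fixed $\rho_0$-size, so Schwarz's lemma gives $u\leq C_0$. In particular $\Delta_0u$ is uniformly bounded.

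For the derivatives we use a truncation argument of the kind found in \cite{BG}. Let $c$ be a median of $u$ on $U$. For $T>0$ put $f=\min(\max(u-c+T,0),2T)$. Since $u\to-\infty$ at the marked points, $f$ has compact support in $X_b^\circ$. By (\ref{liouville}),
\[ \int|\nabla f|^2\,dA_0=-\int f\,\Delta_0u\,dA_0\leq4T\int|K_0|\,dA_0\leq CT. \]
As $T$ is a median of $f$ on $U$, the Poincar\'e--Sobolev inequality gives $\|f-T\|_{L^4(U)}\leq CT^{1/2}$. So the subset of $U$ where $|u-c|\geq T$ has area at most $CT^{-2}$. Hence $u-c$ is uniformly bounded in $L^1(U)$. Interior estimates, and bootstrapping in (\ref{liouville}), complete the proof.
\end{proof}

Near the half-edge $h$ write $\zeta=\log z_h=x+\ii y$, and let $\bar u(x)$ be the mean of $u$ over $y$. At distance $r$ from the boundary of a neck or of a cylindrical end, Schwarz's lemma gives $e^u\leq4/r^2$. Therefore
\begin{equation}\label{neck}
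0\leq\bar u''\leq8/r^2 .
\end{equation}
This applies equally to the metrics defined by an admissible twist on a nodal fibre, with $\bar u''=0$ on flat components. For these, (\ref{asymp}) and (\ref{neck}) give
\begin{equation}\label{flux}
\big|\tfrac12\bar u'(x)-w(h)\big|\leq4/|x|\qquad(x<0).
\end{equation}

\begin{Prop}\label{prop:limit}
Let $(s_k,t_k)\in B^\circ$ tend to $(s,0)$. After passing to a subsequence, there is an admissible twist $w$ such that the metrics converge to those defined by $w$, in the sense of Theorem \ref{thm:space}(a). Under the hypothesis of Theorem \ref{thm:space}(b), $w=w^\lambda$.
\end{Prop}
\begin{proof}
Let $c_{k,v}$ be the value of $u_k$ at a base point on the component $v$. By Lemma \ref{lem:bounds} we may assume that $u_k-c_{k,v}$ converges smoothly on compact subsets of the punctured component, and that $c_{k,v}$ converges in $[-\infty,\infty)$.

If the limit of $c_{k,v}$ is finite, the limiting metric has curvature $-1$. By Proposition \ref{prop:classical}(b) it has angles $2\pi w(h)\geq0$, and $\delta_v>0$ by Gauss--Bonnet. Otherwise the rescaled limit is flat. On each cylindrical end the logarithm of its conformal factor is harmonic with bounded gradient, hence of the form $2w(h)x+O(1)$ for some $w(h)\in\R$. Now Gauss--Bonnet gives $\delta_v=0$.

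By (\ref{neck}), the slope $\bar u_k'$ varies by $O(1/r)$ over the part of a neck or end at distance at least $r$ from its boundary. Letting $k\to\infty$ and then $r\to\infty$, we find that $w(h)=-w(h')$ on edges and $w=a_i$ on legs. So $w$ is a feasible twist, with no edge directed into a hyperbolic vertex. The neck $e$ has length $\log|t_{k,e}|^{-1}$, and integrating the slope along it gives
\begin{equation}\label{heights}
c_{k,v}-c_{k,v'}=\big(2w(h)+o(1)\big)\log|t_{k,e}|^{-1},
\end{equation}
where $h$ is at $v$ and $h'$ is at $v'$. Along a directed edge this tends to $+\infty$. Hence there is no directed cycle, and $w$ is admissible.

For the last statement, note that some vertex is hyperbolic, since $\sum\delta_v>0$. By (\ref{heights}) and connectedness, the limits $y_v=\lim c_{k,v}/2R_k$ exist. They satisfy the hypotheses of Lemma \ref{lem:twists}(a).
\end{proof}

In particular each $w^\lambda$ is admissible. Together with Lemma \ref{lem:twists}(c), this shows that \emph{the admissible twists on a given graph form a connected set.}

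\subsection{Construction of the compactifications}
Consider the pairs $(b,\eta)$, where $b\in B$ and $\eta$ is a smooth one-form on $X_b^\circ$ obeying the bounds which Lemma \ref{lem:bounds} gives for $du$. Give them the topology of convergence of $b$ together with smooth convergence of $\eta$ on compact sets. By the Arzel\`a--Ascoli theorem this space is proper over $B$. It is metrisable, its topology being induced by $b$ and by the integrals of $\eta$ against countably many test forms.

A point $(b,w)\in\widehat B$ determines a one-form $du$ on $X_b^\circ$, even on the flat components, and by (\ref{flux}) this form determines $w$.

\begin{Lem}\label{lem:closure}
This identifies $\widehat B$ with the closure of $\{(b,du):b\in B^\circ\}$.
\end{Lem}
\begin{proof}
The notion of convergence is independent of the chart and of $\rho_0$, since two reference metrics have a smooth ratio away from the special points. So it suffices to consider points over $t=0$. By Proposition \ref{prop:limit}, every such point of the closure comes from an admissible twist, and every $w^\lambda$ occurs. The fibre of the closure over $b$ is compact, and by (\ref{flux}) the twist is a continuous function on it. Lemma \ref{lem:twists}(c) now shows that every admissible twist occurs.
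\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}, except for (c)]
The spaces $\widehat B$, divided by the finite automorphism groups, glue to a topology on $\Mhat$. It is Hausdorff, second countable and proper over $\DM$, hence compact and metrisable. Density of $\M$, surjectivity onto $\DM$, and statements (a) and (b) follow from Lemma \ref{lem:closure} and Proposition \ref{prop:limit}.

To see that $q$ is surjective, take an $a$-stable cone surface. Turn the junctions with $\kappa_j=0$ into marked points and nodes. Replace each other junction by a smooth curve of genus $g_j$, marked by $I_j$ and attached along $H_j$. The twist which equals $b_h$ at each branch is admissible, and contracts to the given surface.

Give $\Mbar$ the quotient topology. The open set $\M$ is saturated, and $q$ is injective on it. It remains to prove that the equivalence relation is closed, for then the quotient is compact and metrisable.

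Suppose $(C_k,w_k)\to(C,w)$ and $(C'_k,w'_k)\to(C',w')$, where $q(C_k,w_k)=q(C'_k,w'_k)$. Pass to a subsequence along which the combinatorial type of this common contraction is fixed. We may also assume that its pieces $X_{v,k}$ converge, in charts, to stable curves $D_v$, and that the contracted subcurves of $C_k$ and of $C'_k$ converge in charts. Then $C$ and $C'$ are both obtained by gluing the $D_v$ to stable curves of genus $g_j$ marked by $I_j\cup H_j$, one for each junction with $\kappa_j>0$.

The fibrewise form $\Omega=\Omega_0+dd^cu$ varies continuously on $\widehat B$. It therefore vanishes on these inserted curves, so they are flat. On $D_v$, in both $C$ and $C'$, the form $2\pi\Omega$ is the limit of the area forms of $X_{v,k}$ along a further subsequence. Thus the same components of $D_v$ are hyperbolic in $C$ and $C'$, with the same metrics. Contraction remembers only the genus and the markings of the inserted curves. Hence $q(C,w)=q(C',w')$.
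\end{proof}

\begin{Lem}\label{lem:rigid}
If condition (d) of Theorem \ref{thm:complex} holds, each stable graph has exactly one admissible twist. Hence $\Mhat\to\DM$ is a homeomorphism.
\end{Lem}
\begin{proof}
By (\ref{junction}), a junction satisfies
\begin{equation}\label{total}
0\leq\sum_{h\in H_j}b_h=\sum_{i\in I_j}(a_i-1)+2-2g_j-|H_j| .
\end{equation}
If all $a_i\leq1$, then $g_j=0$, and the junction has either one branch, or two branches of angle zero.

Suppose instead that we are in the genus zero case of (d). Let $I$ be the set of labels lying beyond a branch $h$, as seen from its junction. The sum of the $\delta_v$ over that part of the curve is $\sum_I(1-a_i)-1-b_h$, and it is positive. Two branches would give two disjoint sets excluded by (d). So every junction has one branch.

In both cases, the set of flat vertices determines the twist at the branches. Each junction is a tree, so the equations $\delta_v=0$ determine the rest. Thus there are finitely many admissible twists. They form a non-empty connected set, so there is exactly one.
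\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}(c)]
Let all $a_i<1$. By (\ref{total}), a junction is either an unlabelled node, or a smooth point carrying labels of total weight $\sum(1-a_i)=1-b_h\leq1$. By Proposition \ref{prop:classical}(a), a component carries the required metric exactly when its weighted log canonical degree is positive, and the metric is then unique. These are Hassett's stability conditions, so the two sets agree. By Lemma \ref{lem:rigid}, $q$ is a map from $\DM$. It contracts rational tails of weight at most $1$ and produces a weighted stable curve, so it is Hassett's reduction morphism \cite[\S 4]{Has}. That morphism is a quotient map, so the topologies agree as well.
\end{proof}

\subsection{Extension of the Weil--Petersson form}
\begin{proof}[Proof of Theorem \ref{thm:form}]
We apply Proposition \ref{prop:primitive} over $B^\circ$, with the cylindrical reference metric $\rho_0$. Its curvature vanishes on the necks and ends. Hence $\pi_*(\Omega_0^2)$ is a smooth, closed, real $(1,1)$-form in the variables $s$ alone, and is the sum of the corresponding forms of the components. Write it as $dd^cG_0(s)$, and put $\Lambda=\Theta+\partial G_0$. Then $\omega_a=-\pi\ii\,d\Lambda$.

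Lift $\partial/\partial s_m$ to the families of components so that it annihilates each $z_h$ on $\{|z_h|\leq1\}$. This gives a lift to the plumbed family, for which the integrand of (\ref{primitive}) is supported outside the necks and ends. It follows that $Q_m$ is a continuous function of $(b,du)$, and so extends to $\widehat B$. At $t=0$, with $w$ fixed, the integral is the sum of the integrals (\ref{primitive}) for the metrics of type $w(v)$ on the components. Applying Proposition \ref{prop:primitive} to each component proves (b).

For an edge $e=\{h,h'\}$, lift $t_e\,\partial/\partial t_e$ to
\[ \xi=t_e\frac{\partial}{\partial t_e}+\chi(x)\frac{\partial}{\partial\zeta},\qquad\zeta=\log z_h, \]
where $\chi=1$ for $x\leq-1$ and $\chi=0$ for $x\geq0$. Where $\chi=1$ this field annihilates $z_{h'}=t_e/z_h$, so it extends as the product lift over the rest of the surface. Formula (\ref{primitive}) becomes
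\[ \Theta(\xi)=\int\chi'(x)P(x)\,dx,\qquad P(x)=\frac1{2\pi}\int_0^{2\pi}\big(u_\zeta^2-2u_{\zeta\bar\zeta}\big)\,dy . \]
Now $2u_{\zeta\bar\zeta}$ equals $e^u$ or $0$, so $\partial_{\bar\zeta}(u_\zeta^2)=\partial_\zeta(2u_{\zeta\bar\zeta})$. Averaging in $y$ shows that $P(x)$ is constant; this is Pohozaev's identity. Therefore $P_e=P(-1)$, which is continuous on $\widehat B$. When $t_e=0$ we may let $x\to-\infty$, and (\ref{asymp}) gives $P_e=w_e^2$. This proves (a).

By (a) and Lemma \ref{lem:twists}(b), the continuous map $(b,w)\mapsto(b,Q,P)$ is injective on $\widehat B$. It is proper, so it is a homeomorphism onto a closed set, in which the graph over $B^\circ$ is dense. Any other form as in (c) differs from $\Lambda$ by a closed $(1,0)$-form. The coefficients of the difference are holomorphic and bounded, so they extend over $B$, and the two closures differ by a translation.
\end{proof}

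\subsection{Complex compactifications}
Since $\omega_a$ is real, $\Lambda+\bar\Lambda$ is closed. Its period around $t_e=0$ is $2\int\operatorname{Im}P_e\,d\arg t_e$. By Theorem \ref{thm:form}(a) this tends to zero as the loop shrinks, so it is zero. Hence there is a real function $\Phi$ on $B^\circ$ with
\[ \Lambda=\partial\Phi,\qquad\omega_a=2\pi^2\,dd^c\Phi . \]
Consider an arc $s=0$, $t_e=\tau^{\lambda_e}$, with positive integers $\lambda_e$. By Theorems \ref{thm:space}(b) and \ref{thm:form}(a), $\tau\partial_\tau\Phi=-\sum\lambda_eP_e$ tends to $-\mathcal E(\lambda)$ as $\tau\to0$. Thus
\begin{equation}\label{growth}
\Phi=-\big(\mathcal E(\lambda)+o(1)\big)\log|\tau|^2 .
\end{equation}

\begin{Lem}\label{lem:moving}
If condition (d) of Theorem \ref{thm:complex} fails, there are a stable graph with two edges, a number $c>0$ and a non-empty open cone of vectors $\lambda$ with the following property. The twist $w^\lambda$ has a single flat vertex, which forms a junction with two branches, and
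\[ (b_1,b_2)=\frac{c\,(\lambda_2,\lambda_1)}{\lambda_1+\lambda_2},\qquad\mathcal E(\lambda)=c^2\frac{\lambda_1\lambda_2}{\lambda_1+\lambda_2}. \]
\end{Lem}
\begin{proof}
Suppose first that $g\geq1$ and $a_1>1$. Let $v_0$ be a rational vertex carrying the first leg. Join it by two edges to a vertex of genus $g-1$ carrying the other legs; this vertex is stable because $2g-2+n>a_1>1$. Put $c=a_1-1$. For positive $b_1,b_2$ with sum $c$, the twist with values $-b_1,-b_2$ at $v_0$ makes $v_0$ flat and the other vertex hyperbolic.

If $g=0$, let $I_0=\{i:a_i>1\}$, which is non-empty. The failure of (d) allows us to partition its complement into sets $I_1$, $I_2$ with $d_j=\sum_{I_j}(1-a_i)-1>0$. Take the chain $v_1,v_0,v_2$ with these legs, and put $c=\sum_{I_0}(a_i-1)$. Since $d_1+d_2-c=n-2-\sum a_i>0$, there is an open interval of pairs with $0<b_j<d_j$ and $b_1+b_2=c$. For these, too, $v_0$ is flat and the other vertices are hyperbolic.

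In both cases, Lemma \ref{lem:twists}(a) shows that the twist is $w^\lambda$ whenever $\lambda_1b_1=\lambda_2b_2$. The formulae follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Lemma \ref{lem:rigid} gives (d) $\Rightarrow$ (c), and (c) $\Rightarrow$ (b) is clear.

Next we prove (d) $\Rightarrow$ (a). By Lemma \ref{lem:rigid}, $\widehat B=B$. The continuous function $P_e$ takes finitely many values on the connected set $\{t_e=0\}$, so it is a constant $w_e^2$ there. Put $G=2\pi^2(\Phi+\sum w_e^2\log|t_e|^2)$. Along any holomorphic disc which lies in $B^\circ$ for $\tau\neq0$,
\[ \frac{\tau\partial_\tau G}{2\pi^2}=\sum_mQ_m\,\tau s_m'+\sum_e(w_e^2-P_e)\frac{\tau t_e'}{t_e}\longrightarrow0 , \]
so $G=o(\log|\tau|)$. Average $G$ over $\aut(C)$. Since discs in the coarse space lift to the chart after a finite base change, $\omega_a$ is mild on $\DM$.

Finally, suppose that (d) fails, and let $Z$ be any complex compactification. We show that $Z$ satisfies neither (a) nor (b). Take the bidisc $\{s=0\}$ in a plumbing chart for the graph of Lemma \ref{lem:moving}. It maps meromorphically to $Z$. After shrinking it, this map becomes holomorphic on the surface obtained by finitely many blow-ups of points.

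Fix a vector $\lambda^0$ of irrational slope in the cone of the lemma. We claim that the blown-up surface has a point with local coordinates $(x_1,x_2)$ in which
\[ t_e=x_1^{\mu_e}x_2^{\nu_e}\qquad(e=1,2), \]
where $\mu,\nu$ is a basis of $\Z^2$ whose open cone contains $\lambda^0$. This is true before any blowing up. A blow-up elsewhere does not affect it. A blow-up at the point produces two such points, with bases $(\mu+\nu,\nu)$ and $(\mu,\mu+\nu)$, and by irrationality one of them qualifies. This proves the claim.

For positive integers $m,m'$, the arc $(x_1,x_2)=(\tau^m,\tau^{m'})$ has exponents $\lambda=m\mu+m'\nu$. All these arcs have the same limit in $Z$. By Theorem \ref{thm:space}(b) and Lemma \ref{lem:moving}, their limits in $\Mbar$ involve infinitely many different angles. So $Z$ does not satisfy (b).

Suppose $G$ were a potential of mild growth near that point of $Z$. Then $2\pi^2\Phi-G$ is pluriharmonic on a product of punctured discs, so
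\[ 2\pi^2\Phi-G=k_1\log|x_1|^2+k_2\log|x_2|^2+\operatorname{Re}f \]
with $k_1,k_2\in\R$ and $f$ holomorphic off the axes. Restrict to one of our arcs and average over the circle $|\tau|=r$. The mean of $\operatorname{Re}f$ does not depend on $r$. Letting $r\to0$ and using (\ref{growth}), we obtain
\[ 2\pi^2\,\mathcal E(m\mu+m'\nu)=-k_1m-k_2m' . \]
By homogeneity and continuity, $\mathcal E$ is then linear near $\lambda^0$. This contradicts Lemma \ref{lem:moving}, so $Z$ does not satisfy (a).
\end{proof}

\end{document}
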